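# The exact asymptotic cost of finding the root of a growing random tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K(\varepsilon)$ be the least number of vertices that one must list, given only the shape of a large growing random tree, to include its first vertex with probability at least $1-\varepsilon$. We determine $K(\varepsilon)$ up to a factor $1+o(1)$ for uniform attachment, for diffusion on regular trees, and for affine preferential attachment. For uniform attachment and regular trees, only the order of $\log K(\varepsilon)$ was known. For the Barabási–Albert tree, the known estimate $\varepsilon^{-1+o(1)}$ becomes $K(\varepsilon)\sim 2e^{\pi/2}/(\pi\varepsilon)$.

## 1. Introduction

Let $T_1$ be a single vertex $\rho$, the root, and let $T_2$ be an edge. For $n\ge2$, form $T_{n+1}$ by joining a new vertex to $v\in T_n$ with probability

$$\frac{1+\alpha(\deg v-2)}{n-2\alpha}.\tag{1}$$

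There are three cases.

- **Uniform attachment:** $\alpha=0$.
- **Diffusion on the $d$-regular tree**, $d\ge3$: $\alpha=-1/(d-2)$. The weights are proportional to $d-\deg v$.
- **Affine preferential attachment**, $\beta>-1$: $\alpha=1/(2+\beta)$. The weights are proportional to $\deg v+\beta$. The case $\beta=0$ is the Barabási–Albert tree.

An observer sees $T_n$ with uniformly random vertex labels and outputs at most $K$ vertices. Let $e_n(K)$ be the least possible probability of missing $\rho$. Put

$$K(\varepsilon)=\min\{K:\ \sup_n e_n(K)\le\varepsilon\},\qquad \ell=\log(1/\varepsilon).$$

The observer can simulate a further step of the process, so $e_n(K)$ is nondecreasing in $n$, as noted in [5]. The supremum is therefore also the limit.

### Previous results

Bubeck, Devroye and Lugosi [5] posed the problem of determining $K(\varepsilon)$. Crane and Xu [8] showed that in all three cases it is optimal to rank vertices by the rumor centrality of Shah and Zaman [13]. The best bounds on $K(\varepsilon)$ that I know of are as follows.

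- **Uniform attachment and regular trees.** For uniform attachment, [5] proved $K(\varepsilon)\ge\exp\sqrt{\tfrac1{30}\log\tfrac1{2\varepsilon}}$ for small $\varepsilon$. Addario-Berry, Fontaine, Khanfir, Langevin and Têtu [1] proved $K(\varepsilon)=\exp(\Theta(\sqrt\ell))$ in both models, improving the upper bounds of [5] and of Khim and Loh [10]. The constant in the exponent was left undetermined.
- **Barabási–Albert.** Here $c/\varepsilon\le K(\varepsilon)\le\varepsilon^{-1-o(1)}$. The lower bound is from [5]. The upper bound is due to Contat, Curien, Lacroix, Lasalle and Rivoirard [7].
- **Other affine weights.** Banerjee and Bhamidi [2] obtained the upper bound $\varepsilon^{-(2+\beta)/(1+\beta)-o(1)}$ using Jordan centrality, and showed that this exponent is sharp for that method. See [3] for degree centrality.

### New results

**Theorem.** Fix the model and let $\varepsilon\to0$.

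**(a)** For uniform attachment,
$$K(\varepsilon)\sim\frac{e^2}{2\sqrt\pi}\;\ell^{-1/4}\,e^{2\sqrt\ell}.$$

**(b)** For diffusion on the $d$-regular tree, with $A_d=1-\frac{\log(d-1)}{d-2}$,
$$K(\varepsilon)\sim\frac{e^{2A_d}}{\sqrt{2(d-2)A_d}}\;e^{2\sqrt{A_d\ell}}.$$

**(c)** For affine preferential attachment with any $\beta>-1$,
$$K(\varepsilon)\sim\Big(\frac{\kappa_\beta}{(1+\beta)\,\varepsilon}\Big)^{1/(1+\beta)},$$
where $\kappa_\beta\in(0,\infty)$ is the expectation defined in (8).

**(d)** We have $\kappa_0=2e^{\pi/2}/\pi$. Hence, for the Barabási–Albert tree,
$$K(\varepsilon)\sim\frac{2e^{\pi/2}}{\pi\,\varepsilon}=\frac{3.062\ldots}{\varepsilon}.$$

Each statement gives both a lower bound for all algorithms and a matching upper bound valid for all $n$. Part (c) improves the earlier affine bound by a factor of at least order $1/\varepsilon$.

### Method

We start from the approach of Brandenberger, Devroye and Goh [4] to Galton–Watson trees. They factor the likelihood into a term independent of the root and an explicit score. The success probability of the best guess is then an expected normalized score, which they evaluate by concentration.

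We apply this idea to both the best guess and the $j$-th best guess. Comparing the two removes the normalizing sum (Lemma 2). The rare event that the root has rank $j$ is thereby expressed through trees in which the root has rank $1$. It then remains to count the vertices whose score exceeds a threshold.

## 2. Rerooting

Write $u\preceq v$ if $u$ lies on the path from $\rho$ to $v$. Write $|v|$ for the depth of $v$, and $vi$ for its $i$-th child in order of birth. Put $b=1-\alpha\in(0,2]$.

### 2.1 The posterior

We recall the computation from [8, 13]. By (1), a growth history of a given tree has probability

$$\prod_v\prod_{k=1}^{\deg v-1}\big(1+\alpha(k-2)\big)\Big/\prod_{m=2}^{n-1}(m-2\alpha).$$

This does not depend on the history. The number of histories starting at $v$ is $n!$ divided by the product of all subtree sizes in the tree rooted at $v$. Moving the root across an edge, into a component of size $m$, multiplies this number by $m/(n-m)$.

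Let $\pi_n(v)$ be the posterior probability that $v$ is the root. Let $s_{n,v}$ be the fraction of vertices of $T_n$ in the subtree of $v$, with respect to the true root. Then

$$Q_{n,v}:=\frac{\pi_n(v)}{\pi_n(\rho)}=\prod_{\rho\prec u\preceq v}\frac{s_{n,u}}{1-s_{n,u}}.$$

Set $s_{n,v}=Q_{n,v}=0$ before $v$ is born. List the vertices as $v_{n,1},v_{n,2},\dots$ by decreasing $\pi_n$, breaking ties by the observed labels. If $R_n$ is the position of $\rho$ in this list, then $e_n(K)=\mathbb P(R_n>K)$.

### 2.2 The limit tree

We use the following facts about the $(\alpha,\theta)$ Chinese restaurant process [11, §3.2]. A table with $m$ customers has weight $m-\alpha$. When there are $k$ tables, a new table has weight $\theta+k\alpha$. The table frequencies, in order of appearance, converge almost surely to

$$P_i=B_i\prod_{j<i}(1-B_j),\qquad B_i\sim\mathrm{Beta}(1-\alpha,\theta+i\alpha)\text{ independent}.$$

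The frequencies sum to $1$, and $P_1$ is a size-biased pick from the ranked frequencies. If $\alpha<0$, there are $\theta/|\alpha|$ tables and the last $B_i$ equals $1$.

Give each vertex an independent restaurant, with $\theta=1-2\alpha$ at the root and $\theta=1-\alpha$ elsewhere. Send each new vertex down from the root. At $v$, it moves to $vi$ if it joins the existing table $i$, and it attaches to $v$ if it opens a new table. This reproduces (1), because a non-root subtree of size $m$ has total weight $m-\alpha$. This is the split-tree representation of Janson [9].

Thus we have independent *splitting vectors* $(P_{v,i})_i$, and almost surely

$$s_{n,v}\to s_v,\qquad s_\rho=1,\qquad s_{vi}=s_vP_{v,i},\qquad Q_{n,v}\to Q_v:=\prod_{\rho\prec u\preceq v}\frac{s_u}{1-s_u}.$$

The size-biased pick is $\mathrm{Beta}(b,b)$ at the root and $\mathrm{Beta}(b,1)$ elsewhere. So for $v\ne\rho$ and $f\ge0$,

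$$\mathbb E\sum_i f(P_{v,i})=\int_0^1f(x)\,b\,x^{-1-\alpha}\,dx.\tag{2}$$

Also $\mathbb E\sum_iP_{v,i}^2=\mathbb EP_{v,1}\le2/3$ for every $v$. Hence

$$\mathbb E\sum_{|v|=k}s_v^2\le(2/3)^k.\tag{3}$$

**Lemma 1.** Almost surely, the vertices can be listed as $v_1,v_2,\dots$ with $Q_{v_1}>Q_{v_2}>\cdots\to0$, and for each $j$ we have $v_{n,j}=v_j$ for all large $n$.

For uniform attachment, stabilization of the rank of the root was proved in [6].

*Proof.* By Scheffé's lemma, $\sum_i|s_{n,vi}-s_{vi}|\to0$ for every $v$. Fix $x\in(0,1)$. By (3), the set $F_x=\{v:s_v\ge x/2\}$ is finite. For large $n$, every vertex outside $F_x$ whose parent is in $F_x$ has $s_{n,v}<x$. The same then holds for every vertex outside $F_x$.

The maximum of $Q_{n,\cdot}$ is attained at a vertex with $s_{n,v}\ge1/2$. Therefore $Q^*=\sup_{n,v}Q_{n,v}<\infty$. For large $n$, we have $Q_{n,v}\le Q^*x/(1-x)$ outside $F_x$. So $Q_{n,\cdot}\to Q$ uniformly, and only finitely many $Q_v$ exceed any positive level.

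It remains to exclude ties. Siblings have distinct masses almost surely, and hence distinct scores. For any other pair $u\ne v$, assume $|u|\le|v|$ and write $v=wi$. Then $(Q_u,Q_w,s_w)$ is independent of the atomless variable $P_{w,i}$, and $Q_v$ is strictly increasing in that variable. ∎

Let $R$ be the index with $v_R=\rho$. Then $R_n\to R$ almost surely, so

$$K(\varepsilon)=\min\{K:\mathbb P(R>K)\le\varepsilon\}.\tag{4}$$

### 2.3 The rerooting identity

Let $\mathcal C=\{R=1\}$ and $q_j=Q_{v_j}/Q_{v_1}$. Let $c(v)$ be the decreasing rearrangement of $(1-s_v,s_{v1},s_{v2},\dots)$. These are the masses of the components left by deleting $v$. Put $\Xi=(q_j,c(v_j))_{j\ge1}$.

**Lemma 2.** For every $j$ and every measurable $F\ge0$,

$$\mathbb E[F(\Xi);R=j]=\mathbb E[q_jF(\Xi);\mathcal C].\tag{5}$$

In particular,

$$\mathbb P(R=j)=\mathbb E[Q_{v_j};\mathcal C].\tag{6}$$

*Proof.* Define $q_{n,j}$ and $\Xi_n$ in the same way from $T_n$, padding with zeros. They are functions of the observed tree, and $\pi_n(v_{n,j})=q_{n,j}\pi_n(v_{n,1})$. Conditioning on the observed tree gives, for $n\ge j$,

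$$\mathbb E[F(\Xi_n);R_n=j]=\mathbb E[F(\Xi_n)\,q_{n,j}\,\pi_n(v_{n,1})]=\mathbb E[q_{n,j}F(\Xi_n);R_n=1].$$

By Lemma 1 and its proof, $\Xi_n\to\Xi$ almost surely in a countable product of copies of $[0,1]$. So (5) holds for continuous $F$ by bounded convergence. Both sides of (5) define finite Borel measures, which must therefore coincide. Finally, $q_j=Q_{v_j}$ on $\mathcal C$. ∎

By (6), $\mathbb P(R=j)$ is nonincreasing in $j$, so $\mathbb P(\mathcal C)>0$. On $\mathcal C$ all scores are at most $1$, so the children of the root have mass at most $1/2$. Consequently,

$$\text{on }\mathcal C,\text{ for }v\ne\rho:\qquad s_v\le\tfrac12,\qquad Q_v\le\prod_{\rho\prec u\preceq v}2s_u\le2s_v.\tag{7}$$

## 3. Preferential attachment

In this section $0<\alpha<1$. Define

$$\Delta_v=\lim_{x\downarrow0}x^\alpha\#\{i:P_{v,i}\ge x\},\qquad M_v=\sup_{x>0}x^\alpha\#\{i:P_{v,i}\ge x\}.$$

**Lemma 3.** Almost surely $\Delta_v$ exists and is positive. All moments of $M_v$ are finite.

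*Proof.* We use Pitman and Yor [12, Propositions 10 and 14]. Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit-rate Poisson process, and let $\tau=\sum_i\Gamma_i^{-1/\alpha}$. For $\theta=0$, the ranked frequencies have the law of $P_{(i)}=\Gamma_i^{-1/\alpha}/\tau$. For $\theta>-\alpha$, their law is obtained by a change of measure with density proportional to $\tau^{-\theta}$.

Before the change of measure, $\tau$ is stable, with $\mathbb Ee^{-\lambda\tau}=\exp(-\Gamma(1-\alpha)\lambda^\alpha)$. In particular $\mathbb E\tau^r<\infty$ for all real $r<\alpha$.

The law of large numbers gives $\Delta=\tau^{-\alpha}$. Moreover,

$$M=\sup_i iP_{(i)}^\alpha\le\sup_i\frac{i\Gamma_1}{\Gamma_i}\le2\Gamma_1+\sum_i i\,\mathbf 1\{\Gamma_i<i/2\}.$$

For $\theta=0$ the right side has all moments, because $\mathbb P(\Gamma_i<i/2)$ decays exponentially. Since $\tau^{-\theta}\in L^{1+\delta}$ for some $\delta>0$, Hölder's inequality gives the general case. ∎

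Put $D_v=s_v^\alpha\Delta_v$. This is a function of $c(v)$, namely the limit of $x^\alpha$ times the number of entries of $c(v)$ that are at least $x$. Define

$$Z=\sum_vQ_v^\alpha D_v,\qquad \kappa_\beta=\mathbb E[Z^{1/\alpha};\mathcal C].\tag{8}$$

### Proof of (c)

Let $p=1/\alpha=2+\beta$ and $W=\sum_v(2Q_vs_v)^\alpha M_v$. We first show that $W\mathbf 1_{\mathcal C}\in L^p$. By (7),

$$W\mathbf 1_{\mathcal C}\le\sum_{k\ge0}2^{(k+1)\alpha}W_k,\qquad W_k=\sum_{|v|=k}\Big(s_v\prod_{\rho\prec u\preceq v}s_u\Big)^\alpha M_v.$$

For $k\ge1$ we have $W_k=\sum_iP_{\rho,i}^{(k+1)\alpha}W^{(i)}_{k-1}$. Here $W_{k-1}^{(i)}$ is the same functional of the subtree of the $i$-th child, rescaled to mass $1$. These variables are independent of the root's splitting vector.

Let $g_j$ be the larger of the two values of $\|\sum_iP_{v,i}^{j\alpha}\|_p$, for $v=\rho$ and for $v\neq\rho$. Apply Minkowski's inequality conditionally on the top splitting vector, and iterate. This gives

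$$\|W_k\|_p\le g_{k+1}g_k\cdots g_2\,\max_v\|M_v\|_p.$$

Since $\sum_iP_{v,i}^{2\alpha}\le M_v^2\sum_ii^{-2}$, we have $g_2<\infty$. Since $\max_iP_{v,i}<1$, dominated convergence gives $g_j\to0$. So $\|W_k\|_p$ decays faster than any exponential, and $W\mathbf 1_{\mathcal C}\in L^p$.

Now work on $\mathcal C$. We have $Q_{vi}=Q_vs_vP_{v,i}/(1-s_{vi})$, where $s_{vi}\le1/2$ and $s_{vi}\to0$ as $i\to\infty$. Hence $x^\alpha\#\{i:Q_{vi}\ge x\}$ is at most $(2Q_vs_v)^\alpha M_v$, and it tends to $Q_v^\alpha D_v$ as $x\downarrow0$. Summing over $v$ by dominated convergence, we get

$$x^\alpha\#\{v:Q_v\ge x\}\to Z.$$

The left side is at most $1+W$ for $x\le1$. Taking $x=Q_{v_j}$ shows that $j^pQ_{v_j}\to Z^p$ and $j^pQ_{v_j}\le(1+W)^p$. By (6) and dominated convergence,

$$\mathbb P(R=j)\sim\kappa_\beta\,j^{-(2+\beta)}.$$

The constant is finite because $Z\le W$, and positive because $Z\ge\Delta_\rho>0$. Summing gives $\mathbb P(R>K)\sim\kappa_\beta K^{-(1+\beta)}/(1+\beta)$. Now (c) follows from (4). ∎

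### Proof of (d)

Let $\alpha=1/2$. On $\{R=j\}$ we have $D_\rho Z=D_{v_j}\sum_i(q_i/q_j)^{1/2}D_{v_i}$, which is a function of $\Xi$. So (5) gives

$$\mathbb E[D_\rho Z;R=j]=\mathbb E[Q_{v_j}^{1/2}D_{v_j}Z;\mathcal C].$$

Summing over $j$ removes the restriction on $R$:

$$\kappa_0=\mathbb E[D_\rho Z]=\sum_{k\ge0}I_k,\qquad I_k=\mathbb E\Big[\Delta_\rho\sum_{|v|=k}(Q_vs_v)^{1/2}\Delta_v\Big].$$

The root has $\theta=0$, so

$$I_0=\mathbb E\tau^{-1}=\int_0^\infty e^{-\sqrt{\pi\lambda}}\,d\lambda=\frac2\pi.$$

For $k\ge1$ we use three facts.

1. For $v\ne\rho$, we have $\mathbb E\Delta_v=\lim_{x\downarrow0}x^{1/2}(x^{-1/2}-1)=1$, by (2) and domination by $M_v$.
2. By (2), the masses of the children of a non-root vertex of mass $s$ have intensity $\frac12s^{1/2}y^{-3/2}\,dy$ on $(0,s)$.
3. By stick-breaking, $\Delta_\rho=(1-P_{\rho,1})^{1/2}\Delta'$, where $\Delta'$ is independent of $P_{\rho,1}$ and has the non-root law. Since $P_{\rho,1}\sim\mathrm{Beta}(\frac12,\frac12)$ is a size-biased pick,
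$$\mathbb E\Big[\Delta_\rho\sum_if(P_{\rho,i})\Big]=\mathbb E\frac{(1-P_{\rho,1})^{1/2}f(P_{\rho,1})}{P_{\rho,1}}=\frac1\pi\int_0^1f(y)\,y^{-3/2}\,dy.$$

Integrating over the masses $y_1>\dots>y_k$ along the path to $v$ gives

$$I_k=\frac{2^{1-k}}{\pi}\int_{1>y_1>\dots>y_k>0}\ \prod_{i=1}^k\frac1{y_i}\sqrt{\frac{y_i}{1-y_i}}\;dy=\frac2\pi\cdot\frac{(\pi/2)^k}{k!}.$$

Hence $\kappa_0=\frac2\pi e^{\pi/2}$. ∎

## 4. Uniform attachment and regular trees

In this section $a=-\alpha\in[0,1]$, so $b=1+a$. Put

$$A=\int_0^1\frac{y}{a+y}\,dy,\qquad 
G(L)=\begin{cases}\dfrac{e^{2\sqrt L}}{2\sqrt\pi\,L^{1/4}},&a=0,\\[3mm] \sqrt{\dfrac a{2A}}\;e^{2\sqrt{AL}},&a>0.\end{cases}$$

Then $A=1$ for uniform attachment and $A=A_d$ for the $d$-regular tree. Parts (a) and (b) both state that

$$K(\varepsilon)\sim e^{2A}G(\ell).\tag{9}$$

Note that $G(L+y\sqrt L)/G(L)\to e^{y\sqrt A}$ as $L\to\infty$, uniformly for bounded $y$. Below, $c$ and $C$ denote positive constants that depend only on the model and may change from line to line.

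Let $N(L)=\#\{v:Q_v\ge e^{-L}\}$. The main step is a law of large numbers for $N(L)$. We need a very small upper tail, because (6) must be evaluated at the scale $e^{-L}$.

**Proposition 4.** Fix $\delta>0$.

1. For all large $L$, $\ \mathbb P\big(\mathcal C,\ N(L)>(1+\delta)G(L)\big)\le e^{-cL^2}$.
2. As $L\to\infty$, $\ \mathbb P\big(N(L)<(1-\delta)G(L)\big)\to0$.

### 4.1 A first moment

Put $t_v=-\log s_v$. By (2), the increments $t_{vi}-t_v$ at a non-root vertex have intensity $be^{-ay}\,dy$ on $(0,\infty)$. Given $t_u=t$, where $u\ne\rho$, the expected number of $v\succeq u$ with $\sum_{u\prec w\preceq v}t_w\le x$ is therefore

$$h(t,x)=\sum_{k\ge0}h_k(t,x),\qquad h_k(t,x)=\int_{(0,\infty)^k}\mathbf 1\Big\{kt+\sum_{j=1}^kjy_j\le x\Big\}\prod_{j=1}^kbe^{-ay_j}\,dy.$$

Here the increments are numbered from $v$ upwards, and $h_0=\mathbf 1\{x\ge0\}$. The function $h$ is nonincreasing in $t$, nondecreasing in $x$, and zero for $x<0$. For $x\ge0$,

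$$h(t,x)=1+\int_0^\infty h(t+y,\,x-t-y)\,be^{-ay}\,dy.\tag{10}$$

**Lemma 5.** As $x\to\infty$, we have $h(t,x)\sim e^{-t}G(x)$ uniformly for $0\le t\le x^{1/5}$.

*Proof.* Let $m=\lfloor\sqrt{x/A}\rfloor$. Then

$$x=Am^2+O(m),\qquad t=O(m^{2/5}),\qquad Am+x/m=2\sqrt{Ax}+o(1).$$

Let $E_1,E_2,\dots$ be independent standard exponential variables. Put

$$w_k=\prod_{j=1}^k\frac b{a+j/m},\qquad S_k=\sum_{j=1}^k\frac{j}{a+j/m}E_j,$$

and let $f_k$ be the density of $S_k$. Exponential tilting gives $h_k=w_k\,\mathbb E[e^{S_k/m};S_k\le x-kt]$. Write $k=m+r\sqrt m$. For $k\ge1$,

$$\frac{h_k(t,x)}{w_me^{x/m-t}}=\underbrace{\frac{w_k}{w_m}e^{-rt/\sqrt m}}_{U_k}\cdot\underbrace{m\int_0^\infty e^{-z}f_k(x-kt-mz)\,dz}_{V_k}.\tag{11}$$

For every $k\ge0$, the tilting formula shows that the left side is at most $U_k$.

*The factor $U_k$.* We have $w_j/w_{j-1}=(1+\frac{j-m}{bm})^{-1}$ and $t/\sqrt m\to0$. So $U_k=e^{-r^2/(2b)}+o(1)$, uniformly for bounded $r$. The sequence $U_k$ is log-concave and $U_m=1$. Its values near $r=\pm1$ therefore give $U_k\le Ce^{-c|r|}$ for all $k$.

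*The factor $V_k$.* Suppose $m/2\le k\le2m$. Then $\operatorname{Var}S_k$ has order $m^3$, and the coefficients in $S_k$ are at most $m$. So the standardized sum is $\sum_j\gamma_j(E_j-1)$, with $\sum\gamma_j^2=1$ and $\max\gamma_j\to0$. Its characteristic function tends to $e^{-\xi^2/2}$. For large $m$, its modulus is

$$\prod_j(1+\gamma_j^2\xi^2)^{-1/2}\le\Big(1+\xi^4\sum_{i<j}\gamma_i^2\gamma_j^2\Big)^{-1/2}\le(1+\xi^4/4)^{-1/2}.$$

By Fourier inversion, the standardized densities converge uniformly to the normal density. Convolution does not increase the supremum of a density, so $\|f_k\|_\infty\le Cm^{-3/2}$ for all $k\ge m/2$. Thus $V_k\le Cm^{-1/2}$ for these $k$.

For bounded $r$, Riemann sums give

$$\mathbb ES_k=Am^2+\frac rb\,m^{3/2}+O(m),\qquad \operatorname{Var}S_k\sim\sigma^2m^3,$$

where

$$\sigma^2=\int_0^1\frac{y^2}{(a+y)^2}\,dy=2A-\frac1b.$$

Since $kt=o(m^{3/2})$, it follows that, uniformly for bounded $r$,

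$$\sqrt m\,V_k=\frac{e^{-r^2/(2b^2\sigma^2)}}{\sigma\sqrt{2\pi}}+o(1).$$

*Summation.* The terms with $k<m/2$ contribute $O(me^{-c\sqrt m})$ to the sum of (11). The other terms form a Riemann sum dominated by $Ce^{-c|r|}$. Hence

$$\frac{h(t,x)}{w_me^{x/m-t}}\to\int_{\mathbb R}\frac{e^{-r^2/(2b)-r^2/(2b^2\sigma^2)}}{\sigma\sqrt{2\pi}}\,dr=\sqrt{\frac b{2A}}.$$

Finally, $w_m=(bm)^m\Gamma(am+1)/\Gamma(bm+1)$. Stirling's formula gives $w_m\sim e^m/\sqrt{2\pi m}$ if $a=0$, and $w_m\sim\sqrt{a/b}\,e^{Am}$ if $a>0$. Substituting proves the lemma. ∎

### 4.2 Concentration

Let $L$ be large, and write

$$G=G(L),\qquad \eta=L^{-10},\qquad J=\lceil L^2\rceil,\qquad\zeta=e^{L+1}2^{-J}.$$

For every vertex $v$,

$$\mathbb E\,\#\{i>J:P_{v,i}\ge e^{-L-1}\}\le\zeta.\tag{12}$$

Indeed, $\mathbb E\sum_{i>J}P_{v,i}=2^{-J}$ if $a=0$, and there are at most $d\le J$ children if $a>0$. Call $v$ *wide* if the set in (12) is nonempty.

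Call $v$ *heavy* if $s_v\ge\eta$, and *light* otherwise. Let $\partial$ be the set of light vertices with a heavy parent. No vertex of $\partial$ is an ancestor of another, so $\sum_{u\in\partial}s_u\le1$.

Let $\mathcal F_0$ be generated by the finite set of heavy vertices and their splitting vectors. The event that this set equals a given set $F$ depends only on the vectors indexed by $F$. So, given $\mathcal F_0$, the vectors of the light vertices are independent and have the non-root law.

Suppose each $u\in\partial$ is given an $\mathcal F_0$-measurable *budget* $x_u\le L+1$. For $v\succeq u$, put

$$x_v=x_u-\sum_{u\prec w\preceq v}t_w.$$

Call a light vertex $v$ *active* if $x_v\ge0$. Let $X$ be the number of active vertices, and let $\mu=\sum_{u\in\partial}h(t_u,x_u)$.

**Lemma 6.** For large $L$ and any such budgets, on the event $\{\mu\le2G\}$,

$$\mathbb P\big(|X-\mu|>G/L\mid\mathcal F_0\big)\le e^{-cL^2}.$$

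*Proof.* For light $v$, put $H_v=h(t_v,x_v)$. Then $H_v\ge1$ if $v$ is active, and $H_v=0$ otherwise. By monotonicity and Lemma 5,

$$H_{vi}\le H_v\le h(10\log L,L+1)\le2\eta G.$$

Let $\mathcal V_k$ be the set of active vertices $k$ generations below $\partial$. Let $\mathcal F_k$ extend $\mathcal F_0$ by the splitting vectors of the light vertices fewer than $k$ generations below $\partial$. Put

$$\mu_k=\sum_{j<k}|\mathcal V_j|+\sum_{v\in\mathcal V_k}H_v.$$

Then $\mu_0=\mu$. Each generation lowers the budget by at least $10\log L$, so $\mu_{\lfloor L\rfloor}=X$. Moreover,

$$\mu_{k+1}-\mu_k=\sum_{v\in\mathcal V_k}(Y_v-H_v),\qquad Y_v=1+\sum_iH_{vi}.$$

Given $\mathcal F_k$, these $Y_v$ are independent, and by (10) they have means $H_v$.

Let $Y_v'=1+\sum_{i\le J}H_{vi}$, so that $0\le Y'_v\le(J+1)H_v$. An active child $vi$ has $P_{v,i}\ge s_{vi}\ge e^{-L-1}$. So (12) gives

$$\mathbb P(Y_v\ne Y_v'\mid\mathcal F_k)\le\zeta,\qquad0\le H_v-\mathbb E[Y'_v\mid\mathcal F_k]\le\zeta H_v.$$

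Suppose $\mu_k\le3G$. Then $|\mathcal V_k|\le3G$ and $\sum_{\mathcal V_k}H_v^2\le6\eta G^2$. Truncation changes the total mean by at most $3\zeta G\le G/(2L^2)$. Hoeffding's inequality for the $Y_v'$ now gives

$$\mathbb P\Big(|\mu_{k+1}-\mu_k|>\frac G{L^2}\;\Big|\;\mathcal F_k\Big)\le3G\zeta+2\exp\Big(-\frac1{12L^4(J+1)^2\eta}\Big)\le e^{-cL^2}.$$

Until the first increment of absolute value greater than $G/L^2$, we have $\mu_k\le2G+G/L\le3G$. A union bound over $k<\lfloor L\rfloor$ completes the proof. ∎

### 4.3 Proof of Proposition 4

**Upper bound.** For $u\in\partial$, take $x_u=L+1$ if $t_u\le L+1$, and $x_u=-1$ otherwise.

Suppose $\mathcal C$ holds, $v\succeq u\in\partial$, and $Q_v\ge e^{-L}$. By (7), $t_u\le t_v\le L+1$. Every light $w$ has $t_w\ge1$ and $\log(1-s_w)\ge-2\eta$. Since $Q_u\le1$,

$$L\ge\log\frac{Q_u}{Q_v}=\sum_{u\prec w\preceq v}\big(t_w+\log(1-s_w)\big)\ge(1-2\eta)\sum_{u\prec w\preceq v}t_w.$$

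As $L/(1-2\eta)\le L+1$, the vertex $v$ is active. Thus, on $\mathcal C$,

$$N(L)\le X+\#\{\text{heavy vertices}\}.\tag{13}$$

By (3), there is a heavy vertex at depth $J$ with probability at most $\eta^{-2}(2/3)^J$. Also by (3), the expected number of heavy vertices is at most $3\eta^{-2}$. Whether $v$ is heavy is independent of its own splitting vector. So some heavy vertex is wide with probability at most $3\eta^{-2}\zeta$.

These two events belong to $\mathcal F_0$ and have total probability at most $e^{-cL^2}$. Suppose neither occurs. Each generation has at most $1/\eta$ heavy vertices, so there are at most $J/\eta$ in all. Hence at most $J^2/\eta$ vertices $u\in\partial$ have $t_u\le L+1$.

Split the sum defining $\mu$ according to whether $t_u\le\log^2L$. By Lemma 5 and monotonicity,

$$\mu\le(1+o(1))\,G\sum_{u\in\partial}s_u+\frac{J^2}{\eta}\cdot2e^{-\log^2L}\,G\le(1+o(1))\,G,$$

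where the $o(1)$ terms are deterministic. Since $J/\eta=o(G)$, part 1 follows from (13) and Lemma 6.

**Lower bound.** Call $u\in\partial$ *good* if $t_u\le\log^2L$ and $|u|\le\log^2L$. Take $x_u=L-\log^4L$ for good $u$, and $x_u=-1$ otherwise.

An active vertex $v$ then has $\sum_{\rho\prec w\preceq v}t_w\le L$, so $Q_v\ge e^{-L}$. Hence $N(L)\ge X$. By Lemma 5,

$$\mu=(1+o(1))\,G\sum_{u\text{ good}}s_u.$$

By Lemma 6, it suffices to show that the last sum tends to $1$ in probability. The sum is at most $1$, so it is enough that its mean tends to $1$.

Follow a random ray from the root, stepping from $v$ to $vi$ with probability $P_{v,i}$. The mean in question is the probability that the first light vertex on the ray is good. Along the ray, the increments of $t$ are independent. The first has a fixed law, and the others are exponential with rate $b$. So the level $10\log L$ is crossed within $\log^2L$ steps with probability tending to $1$, and the overshoot is tight. This proves part 2. ∎

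### 4.4 Proof of (a) and (b)

The function $G$ is eventually increasing. For large $j$, define $L_j$ on this increasing branch by $G(L_j)=j$. Put $p_j=\mathbb P(R=j)$. Note that $Q_{v_j}\ge e^{-L}$ if and only if $N(L)\ge j$.

Fix $y>0$ and let $L^\pm=L_j\pm y\sqrt{L_j}$. Then $G(L^\pm)/j\to e^{\pm y\sqrt A}$. Using (6), Proposition 4, and $Q_{v_j}\le1$ on $\mathcal C$, we obtain

$$(\mathbb P(\mathcal C)-o(1))\,e^{-L^+}\le p_j\le e^{-L^-}+e^{-c(L^-)^2}.$$

Since $y$ is arbitrary,

$$\log p_j=-L_j+o(\sqrt{L_j}).\tag{14}$$

The derivative of $\log G$ with respect to $\sqrt L$ tends to $2\sqrt A$. So for $j'\ge j\to\infty$,

$$\sqrt{L_{j'}}-\sqrt{L_j}=(1+o(1))\frac{\log(j'/j)}{2\sqrt A}.\tag{15}$$

By (14) and (15), $p_{2j}/p_j\to0$. Let $K'=K+\lceil K/\log K\rceil$. Since $p_j$ is nonincreasing, for large $K$ we have

$$\frac K{\log K}\,p_{K'}\le\mathbb P(R>K)\le\sum_{i\ge0}2^iK\,p_{2^iK}\le2K\,p_K.$$

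By (15), $L_{K'}=L_K+o(\sqrt{L_K})$. Also $\log K=2\sqrt{AL_K}+O(\log L_K)$. Therefore

$$-\log\mathbb P(R>K)=L_K-2\sqrt{AL_K}+o(\sqrt{L_K}).$$

Taking square roots,

$$\sqrt{-\log\mathbb P(R>K)}=\sqrt{L_K}-\sqrt A+o(1).$$

Now take $K=K(\varepsilon)$, which tends to infinity as $\varepsilon\to0$. By (4), $\mathbb P(R>K)\le\varepsilon<\mathbb P(R>K-1)$. By (15), $\sqrt{L_K}-\sqrt{L_{K-1}}\to0$. Hence

$$\sqrt{L_K}=\sqrt\ell+\sqrt A+o(1).$$

It follows that $K=G(L_K)\sim e^{2A}G(\ell)$, which is (9). ∎
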